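\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Aut}{\mathrm{Aut}_f}
\newcommand{\al}{\alpha}
\newcommand{\gm}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\pd}{\partial}
\newcommand{\td}{\tilde}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
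\newtheorem{exple}{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Stability groups of real hypersurfaces in $\C^2$]{Stability groups of real hypersurfaces in $\C^2$: optimal bounds and convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ebenfelt, Lamel and Zaitsev attached a finite set $\Lambda$ of lattice points to a Levi non-flat hypersurface in $\C^2$, and bounded the stability group for certain $\Lambda$. We find, for every $\Lambda$, the largest possible dimension of the formal stability group and the exact jet order needed to determine automorphisms. We also decide for every $\Lambda$ whether formal equivalences must converge; they do whenever $\Lambda$ has more than one point. This follows from a necessary and sufficient condition for an infinite type hypersurface to admit a divergent formal equivalence.
\end{abstract}
\maketitle

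\section{Introduction}

Consider a real-analytic hypersurface $M\subset\C^2$ that passes through the origin and is not Levi flat. The germs of biholomorphisms that fix $0$ and preserve $M$ make up its stability group. Allowing formal power series gives the formal stability group $\Aut(M,0)$. One would like to read off from a few terms of a defining equation how large this group can be, which jets determine its elements, and whether they converge.

Ebenfelt, Lamel and Zaitsev \cite{ELZ} introduced for this purpose a finite invariant set $\Lambda_M$ of triples $(\al,n,\mu)$. Assuming that $\Lambda_M$ has at least two points, one of them with $\al\ne n$, they proved that $\dim\Aut(M,0)\le1$, bounded the jet order, and gave an arithmetic condition for the group to be finite. Their tool is a formal normal form, which yields a biholomorphic classification in the finite type case.

At points of finite type the stability groups have since been described by Kol\'a\v r \cite{K1,K2}, and formal equivalences converge by \cite{BER}. At points of infinite type, Kossovskiy and Shafikov proved that the algebra of convergent infinitesimal automorphisms has dimension at most $5$ \cite{KS2}, and discovered that formal equivalences can diverge \cite{KS1}. Formal equivalences are nevertheless Taylor series of smooth CR maps \cite{KLS}. They converge in the $1$-infinite type case \cite{JL} and under Fuchsian conditions \cite{KL,EKL2}. Normal forms were constructed in \cite{ELZ2,EKL} at generic points of infinite type, that is, for $\Lambda_M=\{(1,1,m)\}$. The remaining, exceptional, points are listed as an open problem in \cite[\S1.5]{EKL}.

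In this paper we remove both hypotheses of \cite{ELZ} and find the optimal dimension bound and jet order for every invariant set (Theorem~\ref{T:bounds}). We also find all invariant sets that force formal equivalences to converge (Theorem~\ref{T:conv}). Among them are all sets with at least two points, so the normal form of \cite{ELZ} solves the biholomorphic equivalence problem in infinite type to the same extent as the formal one. Our main technical result (Theorem~\ref{T:crit}) applies to each hypersurface individually: a divergent formal equivalence exists exactly when the linearized mapping equation has a formal solution with an exponential factor.

The results are stated in Section~\ref{S:main}. Section~\ref{S:generic} gives the bounds that come from generic points, and Section~\ref{S:pairs} those that come from invariant pairs. The two directions of Theorem~\ref{T:crit} are proved in Sections~\ref{S:conv} and~\ref{S:div}. Section~\ref{S:ex} contains the examples that show sharpness.

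\section{Main results}\label{S:main}

All hypersurfaces are real-analytic or formal, pass through $0$, and are not Levi flat. Equivalences are invertible and fix $0$. In normal coordinates (see \cite{BERbook}) the complexification $\cM$ of $M$ is given by
\[
w=Q(z,\chi,\tau)=\tau+U(z,\chi,\tau),\qquad U(z,0,\tau)=U(0,\chi,\tau)=0,
\]
where $\chi,\tau$ stand for $\bar z,\bar w$. Write $U=\sum q_{\al,\mu}(\chi)z^\al\tau^\mu$, and set $(\al,\mu)\preceq(\beta,\nu)$ if $\al+\mu\le\beta+\nu$ and $\mu\le\nu$. Following \cite{ELZ}, the minimal pairs with $q_{\al,\mu}\not\equiv0$ are called \emph{invariant pairs}. The set $\Lambda_M$ consists of the triples $(\al,n,\mu)$, where $(\al,\mu)$ is an invariant pair and $n$ is the vanishing order of $q_{\al,\mu}$.

It is shown in \cite{ELZ} that $\Lambda=\Lambda_M$ is a formal invariant, that $n\ge\al$, and that $H=(F,G)\mapsto(F_z(0),G_w(0))$ is a homomorphism
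\[
\pi\colon\Aut(M,0)\to C_\Lambda:=\{(c,r)\in\C^*\times\R^*\colon c^\al\bar c^{\,n}r^{\mu-1}=1\text{ on }\Lambda\}.
\]
Call a nonempty finite set $\Lambda$ of integer triples \emph{admissible} if $n\ge\al\ge1$ and $\mu\ge0$ on $\Lambda$, and distinct triples have incomparable pairs $(\al,\mu)$. These are exactly the invariant sets, since $\Lambda$ is realized by
\begin{equation}\label{E:model}
\imag w=\sum_{(\al,n,\mu)\in\Lambda}\real(z^\al\bar z^n)(\real w)^\mu .
\end{equation}
Let $m$ be the least $\mu$ occurring in $\Lambda$. It is the order of $U$ in $\tau$, so $m=0$ means finite type. Put $\delta_\Lambda=1$ if $\al=n$ throughout $\Lambda$, and $\delta_\Lambda=0$ otherwise.

\begin{defin}
An admissible set with $\#\Lambda\ge2$ is \emph{resonant of index $k$} if $m\ge1$ and there are an integer $k\ge1$ and a number $s$ such that
\begin{equation}\label{E:line}
\mu=k+s(\al+n)\quad\text{for all }(\al,n,\mu)\in\Lambda .
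\end{equation}
\end{defin}

The index is unique, because distinct triples have distinct $\mu$. They also have distinct $\al$.

Each $\Aut(M,0)$ is a closed Lie subgroup of a jet group (Lemma~\ref{L:Lie}). Let $d(\Lambda)$ be its largest dimension among formal $M$ with $\Lambda_M=\Lambda$. Let $j(\Lambda)$ be the least $j\ge1$ such that $j$-jets determine the automorphisms of all these $M$, with $j(\Lambda)=\infty$ if there is no such $j$.

\begin{thm}\label{T:bounds}
Let $\Lambda$ be admissible and let $\Lambda_M=\Lambda$.
\begin{enumerate}
\item[(a)] If $\#\Lambda\ge2$ and $\Lambda$ is not resonant, then $d(\Lambda)=\delta_\Lambda$ and $j(\Lambda)=1$. The map $\pi$ embeds $\Aut(M,0)$ in $C_\Lambda\subset{\sf U}(1)\times\{\pm1\}$, and it is onto for \eqref{E:model}.
\item[(b)] If $\#\Lambda\ge2$ and $\Lambda$ is resonant of index $k$, then $d(\Lambda)=\delta_\Lambda+1$ and $j(\Lambda)=k$. The kernel of $\pi$ is trivial or isomorphic to $\R$, and it is trivial if $k=1$.
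\item[(c)] If $\Lambda=\{(\al,n,m)\}$, then $(d(\Lambda),j(\Lambda))$ is given by
\[
\begin{array}{c|cccc}
 &\al=n=1&\al=n\ge2&1=\al<n&2\le\al<n\\ \hline
m=0&(5,2)&(3,2)&(1,1)&(1,1)\\
m\ge1&(5,\infty)&(3,\infty)&(3,\infty)&(2,\infty)
\end{array}
\]
\end{enumerate}
The same values result if only real-analytic hypersurfaces and convergent automorphisms are allowed.
\end{thm}

\begin{cor}
All hypersurfaces with invariant set $\Lambda$ have finite stability group if and only if $\#\Lambda\ge2$, $\delta_\Lambda=0$ and $\Lambda$ is not resonant.
\end{cor}

For $\delta_\Lambda=0$ and $m\ge1$, the upper bounds in (a) and (b) are those of \cite[Theorem 1]{ELZ}. The bound $1$ fails without the hypothesis $\delta_\Lambda=0$: the set $\{(4,4,1),(2,2,2)\}$ is resonant of index $3$ and has $d(\Lambda)=2$. The upper bounds for $m=0$ are quoted from \cite{CM,K1,K2}, and the bound $5$ is the formal counterpart of the theorem of \cite{KS2}. That high order jets can be needed was first seen in \cite{Kow,Z}.

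\begin{thm}\label{T:conv}
For an admissible $\Lambda$ the following are equivalent, where $M,M'$ range over the real-analytic hypersurfaces with invariant set $\Lambda$:
\begin{enumerate}
\item[(i)] $\#\Lambda\ge2$ or $m\le1$;
\item[(ii)] every formal equivalence $M\to M'$ converges;
\item[(iii)] if $M$ and $M'$ are formally equivalent, they are biholomorphically equivalent;
\item[(iv)] every formal automorphism of $M$ converges.
\end{enumerate}
\end{thm}

Convergence for $m=0$ and $m=1$ is due to \cite{BER} and \cite{JL}, and the divergent examples of \cite{KS1} have $\al=n=1$.

To state the criterion behind Theorem~\ref{T:conv}, put
\[
K_p=\C((t^{1/p})),\qquad B_p=\C[[z,t^{1/p}]][t^{-1}],\qquad p=1,2,\dots
\]
We rename $(z,t)$ as $(z,w)$ or $(\chi,\tau)$ when needed. The symbol $\ord$ always denotes the order in $t$, $w$ or $\tau$. For $\om\in K_p$ set
\[
\cE=\exp\int_\tau^Q\om:=\exp\sum_{j\ge1}\om^{(j-1)}(\tau)\frac{U^j}{j!}\in K_p[[z,\chi]].
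\]

\begin{defin}
Let $m\ge1$. An \emph{$\om$-symmetry} of $M$ is a nonzero quadruple $(f,g,\td f,\td g)\in B_p^4$ such that
\begin{equation}\label{E:sym}
\cE\,\big(g(z,Q)-Q_zf(z,Q)\big)=Q_\chi\td f(\chi,\tau)+Q_\tau\td g(\chi,\tau).
\end{equation}
It is \emph{irregular} if $\ord\om<-1$.
\end{defin}

With the symbol $E=\exp\int\om$, equation \eqref{E:sym} says that the vector field $E(w)(f\pd_z+g\pd_w)+E(\tau)(\td f\pd_\chi+\td g\pd_\tau)$ is tangent to $\cM$. The existence of an irregular symmetry is a formal invariant of $M$ (Remark~\ref{R:change}).

\begin{thm}\label{T:crit}
A real-analytic hypersurface $M\subset\C^2$ of infinite type, not Levi flat, admits a divergent formal equivalence onto some real-analytic hypersurface if and only if it has an irregular symmetry.
\end{thm}

We do not describe the analytic moduli in the divergent case.

\section{The symmetry algebra at a generic point}\label{S:generic}

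Let $\g$ be the complex Lie algebra of pairs $X=(f\pd_z+g\pd_w,\ \td f\pd_\chi+\td g\pd_\tau)$ of formal vector fields that vanish at $0$ and satisfy \eqref{E:sym} with $\cE=1$. It is the complexification of the algebra $\g_\R$ of formal infinitesimal automorphisms vanishing at $0$, which are the pairs with $\td f=\bar f$, $\td g=\bar g$.

We shall change the coordinates $(z,w)$ and $(\chi,\tau)$ independently of each other. Any equation $w=Q$ with $Q(0)=0\ne Q_\tau(0)$ is made normal by the change
\begin{equation}\label{E:normalize}
\tau^*=Q(0,\chi,\tau),\qquad w^*=Q(0,0,\sigma),\quad\text{where }Q(z,0,\sigma)=w .
\end{equation}
Use $(z,\chi,\tau)$ as coordinates on $\cM$ and put
\[
L=\pd_z,\qquad\td L=\pd_\chi-\frac{Q_\chi}{Q_\tau}\pd_\tau,\qquad\lambda=Q_\chi Q_{z\tau}-Q_\tau Q_{z\chi}.
\]
Since $[L,\td L]=\lambda Q_\tau^{-2}\pd_\tau$, coordinate changes multiply the Levi function $\lambda\not\equiv0$ by a unit.

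The next proof is a formal version of the passage to a nearby point used by Isaev and Kruglikov \cite{IK}.

\begin{prop}\label{P:generic}
We have $\dim\g\le5$. If $\Lambda_M=\{(1,n,m)\}$ with $n\ge2$ and $m\ge1$, then $\dim\g\le3$.
\end{prop}

\begin{proof}
Let $\mathfrak p$ be a prime ideal of $R=\C[[z,\chi,\tau]]$, and let $\K$ be an algebraic closure of the fraction field of $R/\mathfrak p$. The Taylor homomorphism
\[
T\colon R\to\K[[z,\chi,\tau]],\qquad Th=\sum_I\frac{\pd^Ih\bmod\mathfrak p}{I!}\,(z,\chi,\tau)^I,
\]
commutes with derivatives. Put $Q^\K=TQ-TQ(0)$. The series in $(z,Q)$ form the kernel of $\td L$, so $T$ takes them to series in $(z,Q^\K)$. Hence $T$ maps $\g$ to symmetries of $w=Q^\K$, which need not vanish at $0$. Linearly independent elements stay independent over $\K$, because some maximal minor of the matrix of their derivatives is a unit of $R$.

Make $Q^\K$ normal, and suppose that $Q^\K(z,\chi,0)$ has a nonzero lowest homogeneous part $P$, of degree $d$. Give $z,\chi$ weight $1$ and $w,\tau$ weight $d$. The lowest weight parts of the elements of $\K\otimes\g$ span an algebra of symmetries of $w=\tau+P$. It has the same dimension as $\g$, and it is solvable if $\g$ is.

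Take first $\mathfrak p=0$. Then $T\lambda(0)\ne0$, so we may assume $P=z\chi$. The symmetry algebra of this model is $\mathfrak{sl}_3(\K)$, so $\g$ is finite dimensional. Its linear parts are triangular, because $g(z,0)=\td g(\chi,0)=0$. Therefore $\g$ is solvable, and its dimension is at most that of a Borel subalgebra, which is $5$.

For the second claim, note that $\lambda/\tau^m$ restricts to $-q_{1,m}'(\chi)$ on the $\chi$-axis. Thus it vanishes at $0$, but not identically on this axis nor, by reality, on the $z$-axis. Let $\sigma$ be an irreducible factor of $\lambda/\tau^m$, of multiplicity $j$, and take $\mathfrak p=(\sigma)$. If $L\sigma$ or $\td L\sigma$ were divisible by $\sigma$, then $\sigma$ would vanish on one of the two axes, by uniqueness for linear differential equations. So both are nonzero in $\K$.

In normal coordinates for $Q^\K$, the restriction of the Levi function to $\tau=0$ therefore begins with $(az+b\chi)^j$, where $ab\neq0$. Hence $P$ exists, $d=j+2\ge3$, and $P_{z\chi}=-(az+b\chi)^j$. After scaling, adding pure terms and writing $y=-\chi$, the model becomes $w-\tau=(z-y)^d$.

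A symmetry of this model is tangent to the Levi degenerate set $\{z=y,\ w=\tau\}$. So it consists of two copies of one field $f\pd_z+g\pd_w$, and
\[
g(y+x,\tau+x^d)-g(y,\tau)=d\,x^{d-1}\big(f(y+x,\tau+x^d)-f(y,\tau)\big).
\]
The coefficient of $x$ gives $g=g(w)$. That of $x^d$ gives $f=g'(w)z/d+h(w)$, and that of $x^{2d-1}$ gives $g''=h'=0$. This leaves three parameters.
\end{proof}

Finite jet determination and jet parametrization are known for real-analytic $M$ \cite{ELZ1,JL}. We include the short argument for the form we need.

\begin{lem}\label{L:Lie}
For large $j$, taking $j$-jets embeds $\Aut(M,0)$ as a closed Lie subgroup of the jet group, with Lie algebra $\g_\R$. The elements of $\ker\pi$ are the maps $\exp X$, where $X\in\g_\R$ has nilpotent linear part.
\end{lem}

\begin{proof}
An element of $\ker\pi$ has unipotent linear part, so it equals $\exp X$ for a unique formal field $X$ with nilpotent linear part. The conditions for $\exp tX$ to preserve $M$ are polynomial in $t$ and hold for integer $t$. Hence $X\in\g_\R$. As $\dim\g<\infty$, jets of a high order determine automorphisms.

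Let $G_i$ be the real algebraic group of $i$-jets that preserve $M$ to order $i$. Its images in $G_j$, for $i\ge j$, are closed subgroups with finitely many components. They decrease with $i$, so they stabilize to a group $G_j^\infty$. The projections $G_{j+1}^\infty\to G_j^\infty$ are onto. The inverse limit of these groups is $\Aut(M,0)$, and that of their Lie algebras is $\g_\R$. The lemma follows.
\end{proof}

\section{Symmetries and invariant pairs}\label{S:pairs}

\subsection{The basic equation}
We assume $m\ge1$ until the last paragraph of this section. Put $\cR=\C[[z,\chi,\tau^{1/p}]]$. Since $Q/\tau$ is a unit, $h(z,Q)\in\cR[\tau^{-1}]$ for every $h\in B_p$. Taylor's formula gives
\begin{equation}\label{E:Taylor}
\cE\,h(z,Q)=\sum_{j\ge0}\big((\pd_\tau+\om)^jh\big)(z,\tau)\frac{U^j}{j!}.
\end{equation}
For an $\om$-symmetry write $b=f(0,\cdot)$, $\td b=\td f(0,\cdot)$ and $\gm=g(0,\cdot)$. Setting $\chi=0$ or $z=0$ in \eqref{E:sym}, we find
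\begin{equation}\label{E:g}
g=\gm(w)+U_\chi(z,0,w)\td b(w),\qquad\td g=\gm(\tau)-U_z(0,\chi,\tau)b(\tau).
\end{equation}
Thus \eqref{E:sym} becomes
\begin{multline}\label{E:basic}
\cE\gm(Q)-\gm(\tau)-\gm(\tau)U_\tau+\cE U_\chi(z,0,Q)\td b(Q)+Q_\tau U_z(0,\chi,\tau)b(\tau)\\
=\cE U_zf(z,Q)+U_\chi\td f(\chi,\tau).
\end{multline}

\begin{lem}\label{L:slope}
If an $\om$-symmetry exists, then $\kappa:=\max(1,-\ord\om)\le m$.
\end{lem}

\begin{proof}
Write \eqref{E:sym} as $\cE h=\td h$, with $h,\td h\in\cR[\tau^{-1}]$. If $h=0$, then setting $\chi=0$ gives $g=0$, and hence $f=0$. Likewise $\td h=0$ gives $\td f=\td g=0$. So $h\td h\ne0$. Differentiation in $z$ gives $\om(Q)U_zh\td h=\td h_zh-h_z\td h$. Comparing orders, we get $\ord\om+m\ge0$.
\end{proof}

In particular $\cE\in1+z\chi\cR$.

\begin{rem}\label{R:change}
Consider a coordinate change, possibly involving $w^{1/p}$ and $\tau^{1/p}$, with $\ord(w^*-w)>m$ and $\ord(\tau^*-\tau)>m$. Split $\int_\tau^w\om$ at $\tau^*$ and $w^*$. This shows that an $\om$-symmetry goes to an $\om$-symmetry, once its two fields are multiplied by $\exp\int_{w^*}^w\om$ and $\exp\int_{\tau^*}^\tau\om$. By Lemma~\ref{L:slope} these factors equal $1$ up to terms of positive order.

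A formal equivalence $(F,G)$ in normal coordinates satisfies $G(z,w)=\bar G(0,w)+O(w^{m+1})$. It is therefore such a change composed with a common reparametrization of $w$ and $\tau$, under which $\om\,dw$ transforms as a form. So the existence of an irregular symmetry is invariant.
\end{rem}

Let $l=\min(\ord f,\ord\td f,\ord\gm-\kappa)$. Dividing the two fields by $w^l$ and $\tau^l$ replaces $\om$ by $\om+l/w$, keeps $\kappa$, and makes $l=0$. We call the resulting symmetry \emph{reduced}. Its \emph{leading constants} are $a_0=f_z(0,0)$, $\td a_0=\td f_\chi(0,0)$ and the coefficient $\gm_0$ of $w^\kappa$ in $\gm$. Let $\om_0$ be the coefficient of $w^{-\kappa}$ in the new $\om$.

For $(\al,n,\mu)\in\Lambda$, let $J\subset\cR$ be the ideal generated by the $z^\beta\tau^\nu$ with $\nu>\mu$ or $\beta+\nu>\al+\mu$. Define $\td J$ in the same way with $\chi$ in place of $z$. The definition of $\Lambda$ and the reality of $M$ (see \cite[\S2]{ELZ}) give
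\begin{equation}\label{E:cong}
\begin{gathered}
U\in z\chi\tau^m\cR,\\
U\equiv q(\chi)z^\al\tau^\mu\bmod J,\qquad U\equiv\td q(z)\chi^\al\tau^\mu\bmod\td J,
\end{gathered}
\end{equation}
where $q$ and $\td q$ vanish to order exactly $n$. The ideal $J$ is stable under $z\pd_z$, $\tau\pd_z$, $\tau\pd_\tau$, $\pd_\chi$, and under setting $z=0$ or $\chi=0$. The three lemmas below use only \eqref{E:cong}, and not the reality of $U$.

Let $(\al_1,n_1,m)$ be the triple with least $\mu$. For these lemmas we assume $\al_1\ge2$, which is automatic if $\#\Lambda\ge2$. The first is a twisted infinitesimal form of the basic equation of \cite{ELZ}.

\begin{lem}\label{L:lead}
Suppose $U$ has integer exponents. A reduced $\om$-symmetry satisfies $\ord b\ge1$, $\ord\td b\ge1$, $(a_0,\td a_0,\gm_0)\ne0$ and, for all $(\al,n,\mu)\in\Lambda$,
\begin{equation}\label{E:lead}
\al a_0+n\td a_0=na_0+\al\td a_0=c_\mu:=
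\begin{cases}\gm_0(\om_0+1-\mu),&\kappa=1,\\ \gm_0\om_0,&\kappa>1.\end{cases}
\end{equation}
\end{lem}

\begin{proof}
By \eqref{E:Taylor} and $\kappa\le m$,
\begin{equation}\label{E:gam}
\cE\gm(Q)-\gm(\tau)\in(\gm'+\om\gm)U+z\chi U\cR .
\end{equation}
Consider \eqref{E:basic} modulo $(z^{\al_1},\tau^{m+1})$. This ideal contains $U$, $U_\chi$ and $\tau U_\tau$. As $\al_1\ge2$, it also contains $U_z(0,\chi,\tau)$. The only term that can survive is $\al_1q(\chi)z^{\al_1-1}\tau^mb(\tau)$, so $\ord b\ge1$. In the same way $\ord\td b\ge1$.

Now fix a triple and consider \eqref{E:basic} modulo $J$. All terms containing $b$ or $\td b$ lie in $J$, because $\tau U_z$ and $\tau U_\chi$ do. What remains is the first of the identities
\[
c_\mu q(\chi)=\al a_0q(\chi)+\td f(\chi,0)q'(\chi),\qquad
c_\mu\td q(z)=\al\td a_0\td q(z)+f(z,0)\td q'(z).
\]
The second is obtained modulo $\td J$. Their lowest terms give \eqref{E:lead}. If all leading constants vanished, these identities would give $f(z,0)=\td f(\chi,0)=0$, and the symmetry would not be reduced.
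\end{proof}

\subsection{Normalization of a symmetry}
Equations \eqref{E:lead} allow a rotation as leading term when $\delta_\Lambda=1$. They also allow an irregular dilation when $\al+n$ is constant on $\Lambda$. To treat these cases we normalize the vector field, in the manner of Poincar\'e and Dulac.

\begin{lem}\label{L:normal}
In the situation of Lemma~\ref{L:lead}, assume $a_0\td a_0\ne0$ and $\ord\gm>1$. There are changes of $(z,w^{1/p})$ and of $(\chi,\tau^{1/p})$ that preserve \eqref{E:cong} and the leading constants, after which
\begin{equation}\label{E:diag}
f=a(w)z,\quad g=\gm(w),\quad\td f=\td a(\tau)\chi,\quad\td g=\gm(\tau),
\end{equation}
and still $\ord\gm>1$. If moreover $\gm_0=0$, the new $U$ is a series in $z\chi$ and $\tau^{1/p}$.
\end{lem}

\begin{proof}
By \eqref{E:g} we have $\ord g>1$. Since $\ord b\ge1$, the map
\[
\beta\mapsto\beta-a_0^{-1}\big(f(\beta,w)-\beta'g(\beta,w)\big)
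\]
is a contraction of $w\C[[w^{1/p}]]$. Its fixed point is an invariant curve $z=\beta(w)$ of $f\pd_z+g\pd_w$. We get an invariant curve $\chi=\td\beta(\tau)$ in the same way.

Replace $z$ by $z+\beta(w)$ and $\chi$ by $\chi+\td\beta(\tau)$, and solve the equation of $\cM$ as $w=\tau+U_1$. Both shifts are divisible by $\tau$ on $\cM$. So $U_1\in\tau^m\cR$ still satisfies the two congruences in \eqref{E:cong}. Now apply \eqref{E:normalize}. On $\cM$,
\[
w^*-\tau^*=U_1(z,\chi,\tau)-U_1(z,0,\sigma)+U_1(0,0,\sigma)-U_1(0,\chi,\tau).
\]
The last three terms lie in $J\cap\td J$ for every triple. Taking the triple with $\mu=m$, we see that they have order greater than $m$. Hence \eqref{E:cong} holds in the new coordinates, Remark~\ref{R:change} applies, and the leading constants and the inequality $\ord\gm>1$ are unchanged.

We now have $b=\td b=0$, so $g=\gm(w)$ and $\td g=\gm(\tau)$. Put $a(w)=f_z(0,w)$. The field multiplies $z^*=z+\sum_{j\ge2}h_j(w)z^j$ by $a(w)$ provided that each $((j-1)a+\gm\pd_w)h_j$ equals a series determined by the preceding $h_i$. These operators are invertible on $\C[[w^{1/p}]]$, so $z^*$ exists. Treating $\chi$ in the same way gives \eqref{E:diag} and preserves \eqref{E:cong}.

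Equation \eqref{E:basic} now reads
\begin{equation}\label{E:diag2}
\cE\gm(Q)-\gm-\gm U_\tau=\cE a(Q)zU_z+\td a\chi U_\chi .
\end{equation}
Write $U=\sum c_{ij}(\tau)z^i\chi^j$. By \eqref{E:Taylor},
\begin{equation}\label{E:coef}
(\gm'+\om\gm-ia-j\td a)c_{ij}-\gm c_{ij}'=N_{ij},
\end{equation}
where $N_{ij}$ is a $K_p$-linear combination of products of at least two coefficients of $U$ whose indices add up to $(i,j)$. If $\gm_0=0$, then $\td a_0=-a_0$ by \eqref{E:lead}, so the factor in parentheses has constant term $(j-i)a_0$. For $i\ne j$ the operator on the left is then injective. Induction on $i+j$ gives $c_{ij}=0$ for $i\neq j$.
\end{proof}

\begin{lem}\label{L:circ}
Let $U$ be a series in $z\chi$ and $\tau^{1/p}$, and consider an $\om$-symmetry of the form \eqref{E:diag}, not necessarily reduced. If $\gm=0$, then $\td a=-a$ and $a'+\om a=0$. If $\gm\ne0$, there is a constant $s$ such that, for every $(\al,\al,\mu)\in\Lambda$, the coefficient of $\tau^{-\kappa}$ in $\om+\gm'/\gm-\mu/\tau$ equals $s\al$.
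\end{lem}

\begin{proof}
The right side of \eqref{E:diag2} is $SzU_z$, where
\[
S=\cE a(Q)+\td a=(a+\td a)+(a'+\om a)U+\dots\in\cR[\tau^{-1}].
\]
If $\gm=0$, then $S=0$, which gives the first claim. Otherwise multiply \eqref{E:diag2} by $\tau^\kappa/\gm$. As in \eqref{E:gam}, the left side then lies in $\tau^m\cR$. Hence $\tau^\kappa S/\gm\in\cR$. This series depends only on $z\chi$ and $\tau$; let $s$ be its constant term. Reduction modulo $J$ gives the second claim.
\end{proof}

\subsection{Consequences}

\begin{prop}\label{P:noirr}
If $\#\Lambda_M\ge2$, then $M$ has no irregular symmetry.
\end{prop}

\begin{proof}
Take a reduced irregular symmetry. Then $\kappa>1$, $\om_0\ne0$, and $c=\gm_0\om_0$ in \eqref{E:lead} does not depend on the triple.

Suppose $c=0$. Then $\gm_0=0$, and Lemma~\ref{L:lead} gives $\td a_0=-a_0\ne0$ and $\delta_\Lambda=1$. Apply Lemmas~\ref{L:normal} and~\ref{L:circ}. If $\gm=0$, then $\om=-a'/a$ has at most a simple pole. If $\gm\ne0$, then $\om_0=s\al$ for two different values of $\al$. Both are impossible.

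Suppose $c\ne0$. Since $(\al+n)(a_0+\td a_0)=2c$, the sum $d=\al+n$ is constant on $\Lambda$. So some triple has $\al\ne n$, and therefore $a_0=\td a_0=c/d$. Apply Lemma~\ref{L:normal}. For a nonzero $c_{ij}$ with $i+j$ minimal we have $N_{ij}=0$, and the lowest term of \eqref{E:coef} gives $i+j=d$. Hence $N_{\al n}=N_{n\al}=0$ for every triple. By \eqref{E:cong}, both $c_{\al n}$ and $c_{n\al}$ have order exactly $\mu$. Their two equations give
\[
\frac{2(\gm'+\om\gm)-d(a+\td a)}{\gm}=\frac{c_{\al n}'}{c_{\al n}}+\frac{c_{n\al}'}{c_{n\al}}=\frac{2\mu}{\tau}+\cdots .
\]
The left side is the same for all triples and $\mu$ is not, a contradiction.
\end{proof}

\begin{prop}\label{P:gamma}
Let $\al_1\ge2$. In suitable coordinates the linear map $X\mapsto\gm=g(0,\cdot)$ on $\g$ has the following properties. Its kernel has dimension at most $\delta_\Lambda$ and contains no nonzero element with nilpotent linear part. Its image has dimension at most $2$. If $\gm\ne0$, then \eqref{E:line} holds with $k=\ord\gm$.
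\end{prop}

\begin{proof}
A nonzero $X\in\g$ is a $0$-symmetry. After reduction it has $\kappa=1$ and $\om_0=l$. Suppose first that $\gm_0\ne0$ for every $X\neq0$. Then the kernel is zero, the original $\gm$ has order $l+1$, and the sum of the two equations \eqref{E:lead} is \eqref{E:line}.

Suppose next that some $X\neq0$ has $\gm_0=0$. Then $\delta_\Lambda=1$ and $\td a_0=-a_0\ne0$. Lemma~\ref{L:normal}, with $p=1$, gives coordinates in which $X_0=(z\pd_z,-\chi\pd_\chi)\in\g$. For any $Y\in\g$, the bracket $[X_0,Y]$ has $\gm=f_z(0,\cdot)=\td f_\chi(0,\cdot)=0$. By Lemma~\ref{L:lead} it vanishes, so $Y$ has the form \eqref{E:diag}. Lemma~\ref{L:circ} with $\om=0$ now shows that the kernel is $\C X_0$, and gives \eqref{E:line}.

In both cases the set of orders of the nonzero $\gm$ is finite. By \eqref{E:g} and Lemma~\ref{L:lead}, the bracket of two elements whose $\gm$'s have orders $i\ne j$ has $\gm$ of order $i+j-1$. So the set contains at most one integer greater than $1$, and the image has dimension at most $2$.
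\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{T:bounds}]
Let $m\ge1$. Part (c) follows from Proposition~\ref{P:generic} if $\al=1$, and from Proposition~\ref{P:gamma} if $\al\ge2$.

If $\#\Lambda\ge2$, the image in Proposition~\ref{P:gamma} is zero unless $\Lambda$ is resonant. In the resonant case all its nonzero elements have order $k$, so it has dimension at most $1$. A nonzero element of $\g$ with nilpotent linear part can thus exist only if $k\ge2$. It is then unique up to a factor and has nonzero $k$-jet. Lemma~\ref{L:Lie} gives the bounds in (a) and (b) and the statements on $\ker\pi$. The inclusion $C_\Lambda\subset{\sf U}(1)\times\{\pm1\}$ holds unless all vectors $(\al+n,\mu-1)$ are proportional, which means resonance of index $1$. This last remark is valid for $m=0$ as well.

Let $m=0$. For $\Lambda=\{(1,1,0)\}$ the bounds are in \cite{CM}. Otherwise we use the theorem of Kol\'a\v r (\cite{K1}, \cite[\S\S3--4]{K2}), whose proof is carried out with formal series. It states that either $M$ is equivalent to $\imag w=|z|^{2\al}$, whose stability group has dimension $3$ and is determined by $2$-jets, or all automorphisms are diagonal linear maps in suitable formal normal coordinates. In the second case $\pi$ is injective, and the bounds follow from the equations of $C_\Lambda$.
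\end{proof}

\section{Convergence of formal equivalences}\label{S:conv}

We use the Hukuhara--Turrittin theorem \cite[Ch.~3]{PS}. After extension to some $K_p$, a finite dimensional differential module over $K_1$ has a basis in which
\begin{equation}\label{E:HT}
\nabla=\pd_t+\Omega(t)+N_0/t,
\end{equation}
with $\Omega$ diagonal and $N_0$ constant, nilpotent and commuting with $\Omega$. The module is \emph{regular} if its matrix has at most a simple pole in some basis over $K_1$. It fails to be regular exactly when $\nabla\xi=-\om\xi$ for some $\xi\ne0$ over some $K_p$ and some $\om$ with $\ord\om<-1$.

In this section and the next, $M$ is real-analytic and $m\ge1$. Any real-analytic curve in $M$ through $0$ transversal to the complex tangent is the axis $\{z=0,\ \imag w=0\}$ of some normal coordinates. We take a curve not contained in the Levi degenerate set, so that
\begin{equation}\label{E:axis}
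\lambda(0,0,t)=-Q_{z\chi}(0,0,t)\not\equiv0 .
\end{equation}

\subsection{Reduction to one variable}
Let $H=(F,G)$ be a formal equivalence onto a real-analytic $M'$, given in normal coordinates by $Q'$. Thus
\begin{equation}\label{E:map}
G(z,Q)=Q'\big(F(z,Q),\bar H(\chi,\tau)\big).
\end{equation}
Let $\mathbf H\colon\cM\to\cM'$ be the induced map. The series $\lambda'\circ\mathbf H$ is a unit multiple of $\lambda$. Let $y(t)$ be the vector of all derivatives of order at most $2$ of $H$ and $\bar H$ at $(0,t)$, with constant terms removed. The next lemma rests on the second order equation of the Segre curves, as does the method of \cite{KS1,KLS}.

\begin{lem}\label{L:ode}
We have $y'=A(t,y)/B(t,y)$, with $A,B$ convergent and $B(t,y(t))\ne0$.
\end{lem}

\begin{proof}
Put $w_1=Q_z$ and $w_2=Q_{zz}$. The functions $(z,w,w_1)$ on $\cM$ have Jacobian $\lambda$. The partial derivatives $D_z,D_w,D_1$ with respect to them are therefore meromorphic vector fields with denominator $\lambda$.

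Say that a function has \emph{level $j$} if it is a convergent expression in $z$, $\chi$, $\tau$, $\bar H(\chi,\tau)$ and the $j$-jet of $H$ at $(z,Q)$, divided by a power of $\lambda\cdot(\lambda'\circ\mathbf H)$. With $v=(1,w_1)$, differentiation of \eqref{E:map} in $z$ gives
\begin{gather*}
w_1'\circ\mathbf H=\frac{G_z+w_1G_w}{F_z+w_1F_w},\\
\det\big(dH\,v,\ d^2H(v,v)\big)=(F_z+w_1F_w)^3\,w_2'\circ\mathbf H-w_2\det dH .
\end{gather*}
Use the first formula and the chain rule through $(z',w',w_1')$ to differentiate $\bar H$. This shows that $D_1$ preserves level $1$, while $D_z$ and $D_w$ take level $1$ to level $2$.

The left side of the second formula is a cubic polynomial in $w_1$, with coefficients depending only on $(z,w)$. Applying powers of $D_1$, we see that its four coefficients have level $1$. Applying $D_z$ and $D_w$ to these gives eight linear combinations of third derivatives of $H$, all of level $2$. Denote the two components of $(dH)^{-1}d^3H$ by $\phi$ and $\psi$. Up to the factor $\pm\det dH$ the combinations are
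\[
\psi_{zz\bullet},\quad2\psi_{zw\bullet}-\phi_{zz\bullet},\quad\psi_{ww\bullet}-2\phi_{zw\bullet},\quad\phi_{ww\bullet},\qquad\bullet\in\{z,w\}.
\]
They are linearly independent, so all third derivatives of $H$ have level $2$. Restrict to $z=\chi=0$, use \eqref{E:axis}, and add the conjugate equations.
\end{proof}

\begin{lem}\label{L:param}
For a suitable $N$, write $y=y^N(t)+t^Nx(t)$, where $y^N$ is the Taylor polynomial of degree $N$. Then $H(z,w)=\Psi(z,w,x(w))$ and $\bar H(\chi,\tau)=\td\Psi(\chi,\tau,x(\tau))$, with $\Psi,\td\Psi$ convergent.
\end{lem}

\begin{proof}
Since $G=Q'(F,\bar H(0,w))$ and $\bar x$ is a permutation of $x$, it suffices to treat $F$. Apply $\td L$ to \eqref{E:map} and set $\chi=0$. This gives
\[
\frac{Q'_\chi}{Q'_\tau}\big(F(z,w),\bar H(0,w)\big)+\frac{\td L\bar G}{\td L\bar F}\Big|_{\chi=0}=0 .
\]
It is an equation $R(z,w,F(z,w),y(w))=0$ with $R$ convergent. Along the solution, $R_F$ is a unit multiple of $\lambda(z,0,w)\ne0$. Write it as $w^eD(z)+O(w^{e+1})$ with $D\ne0$.

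We first show that the coefficients of $F=\sum F_i(z)w^i$ converge. For $j\ge e$, the equation modulo $w^{j+1}$ is an analytic system for $F_0,\dots,F_j$. By Artin's theorem \cite{A} it has a convergent solution $F^*$ that agrees with $F$ to any prescribed order in $z$. Then $(F^*-F)S\equiv0$ modulo $w^{j+1}$. Here the difference quotient $S$ has $\ord S\le e$ if the prescribed order is high. So $F_i=F_i^*$ for $i\le j-e$.

Put $F^\circ=\sum_{i\le e+1}F_iw^i$, $F=F^\circ+w^{e+1}h$ and $N=2e+2$. Regard $h$ and $x$ as variables. Taylor's formula, and the fact that the true solution has $h=O(w)$, give
\[
R(z,w,F^\circ+w^{e+1}h,y^N+w^Nx)=w^{2e+1}\big(D(z)h-wS_1(z,w,h,x)\big)
\]
with $S_1$ convergent. Dividing by a unit, we may assume $D=z^\nu$. Let $\Pi(\sum c_iz^i)=\sum_{i\ge\nu}c_iz^{i-\nu}$. Then the true solution satisfies $h=w\Pi S_1(z,w,h,x(w))$, and this equation determines it, by induction on powers of $w$.

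On the other hand, for small $(w,x)$ the map $h\mapsto w\Pi S_1(\cdot,w,h,x)$ is a contraction of a small ball in the Banach algebra with norm $\sum|c_i|\rho^i$, where $\rho$ is small. Its fixed point is holomorphic in $(z,w,x)$ and provides $\Psi$.
\end{proof}

\subsection{The variational module}
By Lemma~\ref{L:ode}, $x(t)$ solves a system $x'=\cA(t,x)$ with entries in $\cO=\C\{t,x\}[1/B]$, for a new $B$ with $B(t,x(t))\ne0$. Let $I$ be the kernel of the evaluation $\cO\to K_1$ at $x=x(t)$. With all derivatives evaluated at $x(t)$, put
\[
W=\{\xi\colon\phi_x\xi=0\text{ for all }\phi\in I\},\qquad\nabla\xi=\xi'-\cA_x\xi,
\]
where $\xi$ runs over column vectors with entries in $K_1$. The derivation $\cD=\pd_t+\cA\cdot\pd_x$ preserves $I$, and for $\phi\in\cO$ we have
\begin{equation}\label{E:var}
(\phi_x\xi)'=(\cD\phi)_x\xi+\phi_x\nabla\xi .
\end{equation}
So $W$ is a differential module. The next lemma is a version, for systems with constraints, of Malgrange's convergence criterion \cite{M2}.

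\begin{lem}\label{L:reg}
If $W$ is regular, then $x(t)$ converges.
\end{lem}

\begin{proof}
Choose a vector $\phi$ of elements of $I$ such that $\phi_x$ is surjective with kernel $W$. Choose an invertible matrix $T=(T_1,T_2)$ over $K_1$ such that $T_1$ is a basis of $W$ in which $\nabla$ has at most a simple pole, and $\phi_xT_2$ is the identity. Put $C=\nabla T_2$.

The series $x(t)$ also solves $x'=\cA+C\phi$. The linearization $\nabla^\sharp=\nabla-C\phi_x$ of this system satisfies $\nabla^\sharp T_1=\nabla T_1$ and $\nabla^\sharp T_2=0$. So $T^{-1}\nabla^\sharp T$ has at most a simple pole. This remains true when $T$ and $C$ are replaced by sufficiently long truncations, and we make this replacement.

Substitute $x=x^{2i}(t)+t^iT(t)v$, where $x^{2i}$ is the Taylor polynomial of degree $2i$. For large $i$ the solution $v(t)$ is a power series without constant term, and $B$ becomes a power of $t$ times a unit of $\C\{t,v\}$. Taylor expansion gives
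\[
tv'=-(tT^{-1}\nabla^\sharp T+i)v+O(t^{i-c}),
\]
where $c$ is independent of $i$ and the right side belongs to $\C\{t,v\}[t^{-1}]$. For large $i$ it is therefore holomorphic. Formal power series solutions of a holomorphic system $tv'=\Phi(t,v)$ converge, by the Briot--Bouquet theorem \cite[Ch.~V]{HS}.
\end{proof}

\begin{proof}[Proof of the ``only if'' part of Theorem~\ref{T:crit}]
Suppose $H$ diverges. By Lemmas~\ref{L:param} and~\ref{L:reg}, $W$ is not regular. So there is a nonzero $\xi\in K_p\otimes W$ with $\nabla\xi=-\om\xi$ and $\ord\om<-1$. The map $\Delta\phi=\phi_x\xi$ is a derivation $\cO\to K_p$ that vanishes on $I$ and on $\C\{t\}$. By \eqref{E:var},
\[
\Delta\cD=(\pd_t+\om)\Delta .
\]
Extend $\Delta$ coefficientwise to $\cO[[z,\chi]]$, with $t=\tau$. The components of $\Delta\Psi=\Psi_x\xi$ and $\Delta\td\Psi=\td\Psi_x\xi$ lie in $B_p$.

These components do not all vanish. Indeed, modulo $I$ and $\C[t]$, each $t^Nx_i$ is a component of some $\pd_z^j\cD^l\Psi(0,t,x)$ or $\pd_\chi^j\cD^l\td\Psi(0,t,x)$. So $\Delta\Psi=\Delta\td\Psi=0$ would force $\xi=0$.

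The series $\hat\Psi=\sum_j(\cD^j\Psi)U^j/j!$ has coefficients in $\cO$ and evaluates to $H(z,Q)$. By \eqref{E:Taylor}, $\Delta\hat\Psi=\cE\cdot(\Delta\Psi)(z,Q)$. Let $\rho=w-Q$ and $\rho'=w'-Q'$. By \eqref{E:map}, all coefficients of $\rho'(\hat\Psi,\td\Psi)$ lie in $I$. Applying $\Delta$, we obtain on $\cM$
\[
d\rho'_{(H,\bar H)}\big(\cE\,\Delta\Psi,\ \Delta\td\Psi\big)=0 .
\]
Since $\rho'(H,\bar H)$ is a unit multiple of $\rho$, this is \eqref{E:sym} for $(f,g)=(dH)^{-1}\Delta\Psi$ and $(\td f,\td g)=(d\bar H)^{-1}\Delta\td\Psi$. We have found an irregular symmetry.
\end{proof}

Together with Lemma~\ref{L:slope} for $m=1$, Proposition~\ref{P:noirr} for $\#\Lambda\ge2$, and \cite{BER} for $m=0$, this proves (i)$\Rightarrow$(ii) in Theorem~\ref{T:conv}. Clearly (ii) implies (iii) and (iv).

\section{Construction of divergent equivalences}\label{S:div}

We now assume that $M$ has an irregular symmetry, and keep \eqref{E:axis}. We shall move each point $(z,w)$ by a local automorphism that depends on $w$. The dependence will be divergent, but with a convergent logarithmic derivative. The following device is familiar from small divisor problems; see \cite{PM}.

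\begin{lem}\label{L:Baire}
Let $h_\eps=\sum h_I(\eps)Z^I$, where $h_I$ is a polynomial of degree at most $|I|$. If $h_\eps$ converges for every real $\eps$, so does $\pd_\eps h_\eps|_{\eps=0}$.
\end{lem}

\begin{proof}
By Baire's theorem there are an interval and a constant $C$ with $|h_I|\le C^{|I|+1}$ on that interval for all $I$. The Bernstein--Walsh inequality gives such a bound on the complex unit disc, with a larger $C$. Now apply Cauchy's estimate.
\end{proof}

\subsection{Symmetries along the axis}
Put $K_0=\C\{t\}[t^{-1}]$. For $p\ge0$, let $\fa_p$ be the Lie algebra of solutions $X$ of \eqref{E:sym}, with $\cE=1$, such that $f,g\in K_p[[z,w-t]]$ and $\td f,\td g\in K_p[[\chi,\tau-t]]$. By \eqref{E:axis} and the weight argument of Proposition~\ref{P:generic}, $\dim\fa_p\le8$. The equations are linear with coefficients in $K_0$, so $\fa_p=K_p\otimes\fa_0$.

The derivative $\nabla=\pd_t$, taken at fixed $w$ and $\tau$, acts on $\fa_p$. Let $X^\flat$ be the restriction of $X$ to $w=\tau=t$, and let $\pd=\pd_w+\pd_\tau$ act componentwise. Then
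\begin{equation}\label{E:flat}
(\pd X)^\flat=\pd_t(X^\flat)-(\nabla X)^\flat .
\end{equation}

Set $\chi=0$ in \eqref{E:sym} and in its $\chi$-derivative. For $X\in\fa_0$ this shows that $g^\flat$ and $Q_{z\chi}(z,0,t)f^\flat$ lie in $\C\{z,t\}[t^{-1}]$. The other two components are treated in the same way. By \eqref{E:flat}, all $(\pd^jX)^\flat$ are quotients of convergent series.

Let $\fs_p\subset\fa_p$ consist of the $X$ for which all $(\pd^jX)^\flat$ have components in $B_p$, where $B_0=\C\{z,t\}[t^{-1}]$. This is a $\nabla$-stable subalgebra. Its defining conditions say that the Weierstrass remainders of the numerators vanish. They are linear with coefficients in $K_0$, so $\fs_p=K_p\otimes\fs_0$.

Multiplying the two fields of an $\om$-symmetry by $\exp\int_t^w\om$ and $\exp\int_t^\tau\om$ gives an $X\in\fs_p$ with $\nabla X=-\om X$. By \eqref{E:flat}, every such $X\neq0$ arises in this way from $X^\flat$. Hence $\fs_1$ is not regular. Moreover, by Lemma~\ref{L:slope}, its normal form \eqref{E:HT} has a pole of order at most $m$.

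Call $X$ real if $\td f=\bar f$ and $\td g=\bar g$. Since $M$ is real, $\fs_0$ has a real basis. The iterates of this basis under $t^m\nabla$ have bounded pole order, so they generate a free $\R\{t\}$-module of finite rank. This gives a real basis $e=(e_1,\dots,e_r)$ of $\fs_0$ with
\[
t^m\nabla e=eA(t),\qquad A\in\R\{t\}^{r\times r}.
\]
Let $T(t,v)$ be the holomorphic solution of $\pd_vT=(1+t^{m-1}v)^{-m}TA(t+t^mv)$ with $T(t,0)=1$. Then
\begin{equation}\label{E:transport}
e(t+t^mv)=e(t)T(t,v).
\end{equation}
Introduce the charts $w=t+t^mv$ and $\tau=t+t^m\td v$. By \eqref{E:transport}, the first field of $e(t)$ equals $e^\flat(z,w)T(t,v)^{-1}$, and similarly for the second. Replace $e$ by $t^Ne$ with $N$ large. Then the $e_i$ are pairs of holomorphic vector fields in $(z,v)$ and $(\chi,\td v)$, holomorphic in $t$ and divisible by $t^2$. Their structure constants are holomorphic in $t$. They are tangent to the zero set of
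\[
\hat\rho=v-\td v-t^{-m}U(z,\chi,t+t^m\td v).
\]

\subsection{The equivalence}
For $u\in t\R[[t]]^r$, let $(S(t),\td S(t))=\exp(eu)$ be the formal time one map, and set
\[
H_u(z,w)=S(w)(z,w).
\]
That is, evaluate $S(t)$ at $(z,v)=(z,0)$, return to the coordinate $w$, and put $t=w$. This is a formal map tangent to the identity, and $\bar H_u(\chi,\tau)=\td S(\tau)(\chi,\tau)$. The formula for the derivative of the exponential gives $t^m(dS)^{-1}\nabla S=e\sigma$, where
\begin{equation}\label{E:sigma}
\sigma=\Theta(t,u)\,\mathcal Lu,\qquad\mathcal Lu=t^mu'+Au,\qquad\Theta(t,u)=\sum_{j\ge0}\frac{(\ad eu)^j}{(j+1)!}.
\end{equation}
Here $\Theta$ is written in the basis $e$. It is holomorphic, and $\Theta(t,0)=1$.

\begin{lem}\label{L:analytic}
If $\sigma$ converges, then $H_u^{-1}(M)$ is real-analytic.
\end{lem}

\begin{proof}
Work in the charts at $t=\tau$. By \eqref{E:transport} and the Campbell--Hausdorff formula,
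\[
S(\tau)^{-1}\circ S(\tau+\tau^mv)=\exp\big(e(\tau)c(\tau,v)\big)
\]
for a formal vector $c$ with $c(\tau,0)=0$. The logarithmic derivative in the parameter $v$ gives
\[
\Theta(\tau,c)\,\pd_vc=(1+\tau^{m-1}v)^{-m}\,T(\tau,v)\,\sigma(\tau+\tau^mv).
\]
This is a nonsingular holomorphic Cauchy problem, so $c$ converges.

The pair $(S(\tau),\td S(\tau))$ preserves the ideal of $\hat\rho$. Hence the equation $\rho\big(H_u(z,\tau+\tau^mv),\bar H_u(\chi,\tau)\big)=0$ is equivalent to
\[
\hat\rho\big(\exp(ec)(z,v),\chi,0\big)=0 .
\]
The left side converges and equals $v-\tau^{-m}U$ modulo $\tau$. So the equation has a convergent solution $v(z,\chi,\tau)$, and $H_u^{-1}(M)$ is given by $w=\tau+\tau^mv(z,\chi,\tau)$.
\end{proof}

\begin{proof}[Proof of the ``if'' part of Theorem~\ref{T:crit}]
Malgrange's index theorem \cite{M1} says that the kernel of a meromorphic connection on formal modulo convergent vectors has dimension equal to its irregularity. So there is a divergent formal vector $u_1$ such that $\sigma_1=\mathcal Lu_1$ converges. Taking the real or imaginary part and removing initial terms, we may assume that $u_1$ is real and of arbitrarily high order.

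By \eqref{E:HT} there are $\nu,c\ge1$ such that, for $i\ge\nu$, each real formal vector of order at least $i+c$ equals $\mathcal Lu$ for a real $u$ of order at least $i$. To see this, solve term by term over $K_p$, and keep the real part of the terms with integer exponents.

Arrange that $\ord u_1\ge\nu+c$. Then $\mathcal Lu=\eps\Theta(t,u)^{-1}\sigma_1$ can be solved recursively by $u=\sum_{j\ge1}\eps^ju_j$, with $u_j$ real and $\ord u_j\ge j\nu$. For this $u$ we have $\sigma=\eps\sigma_1$. By Lemma~\ref{L:analytic}, $H_u^{-1}(M)$ is real-analytic for every real $\eps$.

Suppose all these $H_u$ converge. The coefficient of $\eps^j$ in $H_u$ is divisible by $w^j$, so Lemma~\ref{L:Baire} applies. It shows that $X^\flat$ converges, where $X=eu_1$. Also $\nabla^jX\in\fs_0$ for $j\ge1$, because $\nabla X=t^{-m}e\sigma_1$. By \eqref{E:flat}, all coefficients of $X$ lie in $K_0$. Thus $u_1$ converges, a contradiction. So some $H_u^{-1}$ is a divergent equivalence of $M$ onto a real-analytic hypersurface.
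\end{proof}

\section{Sharpness: Examples}\label{S:ex}

The group $C_\Lambda$ acts linearly on \eqref{E:model}. This gives the lower bounds in Theorem~\ref{T:bounds}(a), and those in (c) for $m=0$ and $\al<n$. For $m=0$ and $\al=n$ they are given by $\imag w=|z|^{2\al}$. The first two examples settle the remaining cases. They are singular pull-backs of rigid hypersurfaces, as in \cite{Z} and \cite[\S5]{ELZ}. Put $P_{\al n}(z,\chi)=(z^\al\chi^n+z^n\chi^\al)/2$.

\begin{exple}
Let $m\ge1$, and suppose \eqref{E:line} holds with an integer $k\ge1$. For $\real w>0$ consider
\[
\imag\eta=\sum_\Lambda P_{\al n}(\zeta,\bar\zeta),\qquad\zeta=zw^s,\quad\eta=\int_1^w\sigma^{-k}d\sigma .
\]
With $w=\tau(1+x)$, the complexified equation is
\[
\int_0^x(1+y)^{-k}dy=2i\sum_\Lambda\tau^{\mu-1}P_{\al n}\big(z(1+x)^s,\chi\big).
\]
It has a holomorphic solution $x(z,\chi,\tau)$ near $0$. By analytic continuation from $\tau>0$, the series $U=\tau x$ defines a real hypersurface $M$. This series lies in the ideal generated by the $z^\al\tau^\mu$. For each triple it is congruent to $2iP_{\al n}\tau^\mu$ modulo $J$. So $\Lambda_M=\Lambda$.

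The field $\pd_\eta=w^{k-1}(w\pd_w-sz\pd_z)$ is tangent to $M$, and its flow has trivial $(k-1)$-jet. If $\delta_\Lambda=1$, then $iz\pd_z$ is tangent too. This completes (b).

If $\Lambda=\{(\al,n,m)\}$, every $k\ge2$ is allowed, so $j(\Lambda)=\infty$. In this case $(\al+n)w\pd_w+(1-m)z\pd_z$ is a further symmetry. Hence $d(\Lambda)\ge2+\delta_\Lambda$.
\end{exple}

\begin{exple}
Let $\Lambda=\{(1,d-1,m)\}$ with $d\ge2$ and $m\ge1$. Put $\ell=m+d-1$ and $P=(z+\chi)^d-z^d-\chi^d$, and consider
\[
\imag\eta=P(\zeta,\bar\zeta),\qquad\zeta=z/w,\quad\eta=w^{-\ell}.
\]
With $w=\tau(1+x)$ this reads $(1+x)^{-\ell}-1=2i\tau^{m-1}P(z/(1+x),\chi)$. It defines a real-analytic hypersurface with invariant set $\Lambda$. We have $\pd_\zeta=w\pd_z$ and $\pd_\eta=-\ell^{-1}w^\ell(z\pd_z+w\pd_w)$. So the three symmetries
\[
\pd_\eta,\qquad\zeta\pd_\zeta+d\,\eta\pd_\eta,\qquad i\pd_\zeta+2d\,\zeta^{d-1}\pd_\eta
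\]
are holomorphic in $(z,w)$ and vanish at $0$. For $d=2$, the rotation $iz\pd_z$ and its bracket with the third field raise the dimension to $5$. This completes the proof of Theorem~\ref{T:bounds}.
\end{exple}

\begin{exple}
Let $\Lambda=\{(\al,n,m)\}$ with $m\ge2$, and put $d=\al+n$ and $P=P_{\al n}$. We show that (iii) and (iv) in Theorem~\ref{T:conv} fail.

For a real formal series $h=1+O(w)$, set
\[
E=\exp\int_\tau^w\frac{d\sigma}{\sigma^mh(\sigma)},\qquad z^\sharp=zh(w)^{-1/d},\qquad\chi^\sharp=\chi h(\tau)^{-1/d}.
\]
With $w=\tau+\tau^mv$, $E$ is a power series in $(\tau,v)$. The real equation
\begin{equation}\label{E:Mh}
E^{1/2}-E^{-1/2}=2iP\big(z^\sharp E^{1/(2d)},\chi^\sharp E^{-1/(2d)}\big)
\end{equation}
can be solved for $v$, and it defines a formal hypersurface $M_h$ with invariant set $\Lambda$. In the coordinates $(z^\sharp,w)$ it depends only on the form $dw/(w^mh)$, so it admits the field $w^mh\pd_w$. In the coordinates $(z,w)$ this field is
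\[
X_h=w^m\big(h\pd_w+d^{-1}h'z\pd_z\big).
\]
Put $\theta=(1-w^mh')/h$ and $\epsilon(w)=\exp\big(d^{-1}\int_\tau^w\theta(\sigma)\sigma^{-m}d\sigma\big)$, so that $\epsilon^d=Eh(\tau)/h(w)$. Multiplying \eqref{E:Mh} by $h(\tau)E^{1/2}$ gives
\[
\int_\tau^w\epsilon(\sigma)^d\sigma^{-m}d\sigma=2iP\big(z\epsilon(w),\chi\big).
\]
Hence $M_h$ is real-analytic whenever $\theta$ converges.

Let $h$ be the formal solution of $w^mh'+(1+w^{m-1})h=1$. Then $h=\sum h_jw^{j(m-1)}$ with $h_0=1$ and $h_{j+1}=-(j(m-1)+1)h_j$. So $h$ diverges, while $M_h$ is real-analytic. By Lemma~\ref{L:Baire}, some automorphism $\exp\eps X_h$ diverges, and (iv) fails.

Let $h^*=1-w^{m-1}$. The forms $dw/(w^mh)$ and $dw/(w^mh^*)$ have the same polar part, so a real formal change of $w$ takes one to the other. Thus $M_h$ and $M_{h^*}$ are formally equivalent. We claim that the elements of $\g_\R$ with zero linear part are the multiples of $X_h$, and likewise for $h^*$. Since $X_{h^*}$ converges and $X_h$ does not, the two hypersurfaces are then not biholomorphic, and (iii) fails.

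To prove the claim, give $w$ weight $1$ and $z$ weight $0$. By \eqref{E:g} and $m\ge2$, the leading term of a nonzero $Y\in\g_\R$ is $w^l(f_l(z)\pd_z+cw\pd_w)$. That of $X_h$ is $w^m\pd_w$. The bracket of the two leading terms is
\[
w^{l+m-1}\big(lf_l\pd_z+c(l+1-m)w\pd_w\big).
\]
If $l\ge1$, iterated brackets with $X_h$ have unbounded orders unless $f_l=0$ and $l=m-1$. As $\dim\g<\infty$, we conclude that $Y\in\R X_h$. If $l=0$ and $Y$ has zero linear part, then $c=0$ and $f_0=O(z^2)$. The coefficient of $z^\al\tau^m$ in \eqref{E:basic} gives $\bar f_0q'=0$, so $f_0=0$, a contradiction. This proves the claim and completes the proof of Theorem~\ref{T:conv}.
\end{exple}

\begin{rem}
Unlike the examples of \cite{KS1}, the hypersurface $M_{h^*}$ is not spherical at generic points if $\al<n$. For $\real w>0$ it is locally equivalent to $\imag w=P(z,\bar z)$. Sphericity would make $P_{zz}$ a cubic polynomial in $P_z$, with coefficients depending on $z$. Then $P_{zz\chi}$ would vanish at the zeros of $P_{z\chi}=\frac{\al n}{2}(z\chi)^{\al-1}(z^{n-\al}+\chi^{n-\al})$ for generic $z$, and it does not.
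\end{rem}

\end{document}
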